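\documentclass[11pt,a4paper]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}

\newcommand{\NP}{\mathrm{NP}}
\newcommand{\enc}[1]{\langle #1\rangle}
\newcommand{\code}{\operatorname{code}}
\newcommand{\low}{\operatorname{low}}
\newcommand{\high}{\operatorname{high}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\zero}{\mathbf{0}}
\newcommand{\one}{\mathbf{1}}

\title{Monotone circuit minimization from truth tables is \\ NP-complete under randomized reductions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Minimum Monotone Circuit Size Problem takes the truth table of a monotone
Boolean function and an integer \(K\), and asks whether \(K\) AND and OR gates
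suffice to compute the function. The problem lies in NP. Its NP-hardness has been
open, and was recently singled out by Cavalar, de Rezende, Gray and Santhanam as a
step towards the NP-hardness of the Minimum Circuit Size Problem. We prove that it
is NP-hard under randomized polynomial-time many-one reductions, even to
approximate within a constant factor \(1+\varepsilon\). The functions are total
and have one output, and the circuits may have any depth.
\end{abstract}

\section{Introduction}

The Minimum Circuit Size Problem (MCSP) asks whether a Boolean function, presented
by its full truth table, has a circuit of a given size. In the Minimum Monotone
Circuit Size Problem (MMCSP), the function is monotone and the circuit may not use
negation. Both problems are in NP, because a candidate circuit can be compared with
every row of the table in polynomial time.

The modern study of MCSP began with Kabanets and Cai~\cite{KC}, and hardness is now
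known for several of its variants. Masek proved NP-hardness for DNF
formulas~\cite{Masek}. Ilango extended this to formulas of constant depth, using
randomized quasipolynomial-time reductions~\cite{Ilango20}, and showed that the
problem for unrestricted formulas is not in P under the Exponential Time Hypothesis
(ETH)~\cite{Ilango21}. For general circuits, NP-hardness under randomized
reductions was proved by Ilango, Loff and Oliveira for functions with many
outputs~\cite{ILO}, and by Hirahara for partial functions~\cite{Hirahara}. The
closest work on monotone circuits is that of Cavalar, de Rezende, Gray and
Santhanam~\cite{CRGS}. They obtain strong inapproximability under the randomized
ETH when the input is a list of labeled examples, and they point to the NP-hardness
of MMCSP itself as an open problem.

In this note we settle that problem for randomized polynomial-time many-one
reductions. Our starting point is the proof, presented by
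Jaakkola~\cite{Jaakkola} and building on Buchfuhrer and Umans~\cite{BU}, that
formula minimization is \(\Sigma_2^p\)-complete under many-one reductions. There,
some variables are made so heavy that a formula within the budget can afford only
one occurrence of each. This dictates the shape of the formula, and the rest of an
explicit budget measures the solution of a covering problem. Two things prevent a
direct transfer. A circuit can reuse a value for free, and a truth table of
polynomial length has only logarithmically many variables with which to simulate
weights. We therefore replace heavy variables by large random tables, and ``occurs
once'' by ``is stored once in the wiring''. Storing a heavy table only once forces
the circuit to evaluate a lighter table first. The number of copies of the lighter
table then measures the solution of a coloring problem.

Several other ingredients come from earlier work. Random tables and counting
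arguments are used for hardness in~\cite{ILO,Ilango20,Hirahara}. Our threshold is
explicit because Lupanov's construction~\cite{Lupanov} matches the counting bound.
The way we replace gates by constants follows the direct sum theorem for monotone
circuits with two outputs, due to Galbiati and Fischer~\cite{GF}. One step is the
usual analysis of the perceptron algorithm~\cite{Novikoff}.

The main reason for studying MMCSP is its relation to MCSP. A well-known reduction
goes from MCSP to the monotone problem (see~\cite{CRGS}), which makes the latter a
natural intermediate target. We do not prove that MCSP is NP-hard, and our lower
bound depends on monotonicity throughout. The result also bears on learning.
Suppose that monotone circuits of size \(K\) on \(\nu\) variables can be learned
with membership queries, to error \(\delta\) under the uniform distribution, in
time \(\mathrm{poly}(\nu,K,1/\delta)\) and by monotone circuits of size at most
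\((1+\varepsilon)K\). Taking \(\delta<2^{-\nu}\) and checking the hypothesis
against the truth table solves our gap problem, so \(\NP=\mathrm{RP}\).

\medskip

\noindent\textbf{Use of AI.}
This note and its proof were produced by an AI system (Claude). They have not been
refereed or formally verified.

\section{Preliminaries}

A \textbf{circuit} is a sequence of \(\land\)- and \(\lor\)-gates with two inputs
each. An input is a variable, a constant or an earlier gate. The last gate is the
output, and we may assume that every other gate feeds some later gate. The
\textbf{size} of a circuit is its number of gates, and \(M(f)\) is the least size
of a circuit for the monotone function \(f\). Assignments are ordered and combined
coordinatewise, and \(\zero\) and \(\one\) denote the constant assignments.
Logarithms have base two. We study the following problem.

\begin{center}
\fbox{%
\begin{minipage}{0.92\linewidth}
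\textsc{Minimum Monotone Circuit Size Problem (MMCSP)}

\medskip
\textbf{Input:} The truth table of a monotone function
\(f:\{0,1\}^\nu\to\{0,1\}\) and an integer \(K\).

\smallskip
\textbf{Question:} Is \(M(f)\leq K\)?
\end{minipage}%
}
\end{center}

A \textbf{table} is an arbitrary function \(X:\{0,1\}^m\to\{0,1\}\). For
\(a\in\{0,1\}^m\), let \(\enc{a}\) be the assignment to the \(2m\) variables
\(x_{i,0},x_{i,1}\) that sets exactly the variables \(x_{i,a_i}\) to \(1\). We turn
\(X\) into the monotone function
\[
\widehat X(x):=\bigvee_{a:\,X(a)=1}\ \bigwedge_{i=1}^m x_{i,a_i}.
\]
Thus \(\widehat X(\enc{a})=X(a)\) and \(\widehat X(\zero)=0\). If \(X\) is not
constant, then \(\widehat X(\one)=1\). The next lemma is Lupanov's
construction~\cite{Lupanov}, which we recall to show that it needs no negations.

\begin{lemma}\label{lem:lupanov}
Every table \(X:\{0,1\}^m\to\{0,1\}\) satisfies
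\(M(\widehat X)\leq(1+o(1))2^m/m\).
\end{lemma}

\begin{proof}
Put \(d:=\lceil3\log m\rceil\) and \(h:=m-\lceil5\log m\rceil\). View \(X\) as a
matrix with \(2^d\) rows and \(2^{m-d}\) columns. The monomial of an entry is the
conjunction of a row monomial and a column monomial, and all row and column
monomials together cost \(O(2^{m-d})\) gates. Cut the rows into at most
\(2^d/h+1\) strips of at most \(h\) rows. For each strip and each subset \(J\) of
its rows, take the disjunction of the row monomials of \(J\). Conjoin it with the
disjunction of the monomials of those columns whose ones within the strip lie
exactly in the rows \(J\). The disjunction of all these terms is \(\widehat X\).
Each column is used once per strip, so a strip costs at most
\(2^{m-d}+(h+2)2^h=(1+o(1))2^{m-d}\) gates. Summing over the strips gives the bound.
\end{proof}

To count circuits we use a standard encoding. In a circuit of size \(t\), choose
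one outgoing wire of every gate other than the output. The chosen wires form a
binary tree on the gates. This tree, together with the types of the gates, is the
\textbf{skeleton} of the circuit, and there are at most \(8^t\) skeletons. Exactly
\(t+1\) input positions of gates are not filled by the tree. Each of them carries a
\textbf{label}, which names the variable, constant or node of the skeleton that
feeds it. The skeleton and the labels specify the circuit. The \textbf{labels of a
set} \(S\) of gates are the labels at the input positions of its members. There are
at most \(2|S|\) of them.

We also need the following form of the inequalities of Shearer~\cite{CGFS} and
Finner~\cite{Finner}.

\begin{lemma}\label{lem:shearer}
Let \(\mu\) be the uniform probability measure on a finite product set, and let
\(\mathcal E_1,\dots,\mathcal E_r\) be subsets of it. Suppose that membership in
\(\mathcal E_i\) depends only on a set \(J_i\) of coordinates, and that every
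coordinate lies in at most \(s\) of the sets \(J_i\). Then
\[
\mu(\mathcal E_1\cap\dots\cap\mathcal E_r)\leq\prod_{i=1}^r\mu(\mathcal E_i)^{1/s}.
\]
\end{lemma}

\section{Main result}

\begin{theorem}\label{thm:main}
There are a constant \(\varepsilon>0\) and a randomized polynomial-time algorithm
that maps every 3-CNF formula to an instance \((f,K)\) of \(\mathrm{MMCSP}\) with
the following properties.
\begin{itemize}
\item If the formula is satisfiable, then always \(M(f)\leq K\).
\item If it is unsatisfiable, then \(M(f)>(1+\varepsilon)K\) with probability at
least \(2/3\).
\end{itemize}
In particular, \(\mathrm{MMCSP}\) is \(\NP\)-complete under randomized
polynomial-time many-one reductions.
\end{theorem}

\noindent We reduce from the following promise problem, in which \(k\geq12\) is a
fixed integer.

\begin{center}
\fbox{%
\begin{minipage}{0.92\linewidth}
\textsc{Gap Coloring}

\medskip
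\textbf{Input:} A \(7\)-regular graph \(G\) with \(n\) vertices.

\smallskip
\textbf{Positive instances:} \(G\) is \(3\)-colorable.

\smallskip
\textbf{Negative instances:} Every independent set of \(G\) has at most
\((1/3-2/k)n\) vertices.
\end{minipage}%
}
\end{center}

\noindent This problem is NP-hard for a suitable \(k\). Indeed, for some
\(\varepsilon_0>0\) it is NP-hard to distinguish \(5\)-regular graphs \(G_0\) that
are \(3\)-colorable from those in which every assignment of three colors leaves at
least an \(\varepsilon_0\) fraction of the edges monochromatic~\cite{FHKS,Petrank}.
Let \(G\) be the Cartesian product of \(G_0\) and a triangle. A proper coloring
\(\chi\) of \(G_0\) gives the proper coloring \((v,i)\mapsto\chi(v)+i \bmod 3\) of
\(G\). Conversely, an independent set \(I\) of \(G\) properly colors \(|I|\) of the
\(n/3\) vertices of \(G_0\). Coloring the others arbitrarily leaves at most
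\(5(n/3-|I|)\) of the \(5n/6\) edges monochromatic. In the negative case this gives
\(|I|\leq(1/3-\varepsilon_0/6)n\), so any \(k\geq12/\varepsilon_0\) will do.

From now on \(k\) is fixed, and the constants in asymptotic notation may depend on
it. By taking disjoint copies of \(G\), we may assume that \(n\) is sufficiently
large.

\subsection{The reduction}

Let \(G\) be an instance of \textsc{Gap Coloring}, and let \(\Gamma(v)\) denote the
set of neighbors of a vertex \(v\). Put
\[
\ell:=\lceil\log n\rceil,\qquad m:=3\ell,\qquad T:=2^m/m.
\]
Note that \(n^2=o(T)\). Choose independent, uniformly random tables
\[
A:\{0,1\}^m\to\{0,1\},\qquad
P_j,Q_j:\{0,1\}^{m+4}\to\{0,1\}\quad(j=1,\dots,k).
\]
We call \(A\) the \textbf{light} table and the others the \textbf{heavy} tables. By
Lemma~\ref{lem:lupanov}, the light table costs at most \((1+o(1))T\) gates and each
heavy table at most \((16+o(1))T\).

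We next encode small sets of vertices. Number the vertices by distinct strings in
\(\{0,1\}^\ell\). Greedily assign to each vertex one of \(50\) slots, so that
distinct vertices with a common neighbor get different slots. A \textbf{name} is an
assignment to \(50\) blocks of \(2\ell\) variables, one block per slot. The name
\(\code(v)\) has \(\enc{v}\) in the slot of \(v\) and zeros elsewhere. A name \(y\)
represents the set \(\{v\mid\code(v)\leq y\}\). Thus \(\zero\) represents the empty
set, \(\code(v)\) represents \(\{v\}\), and \(\bigvee_{u\in\Gamma(v)}\code(u)\)
represents \(\Gamma(v)\).

The variables of our function are divided into \(k\) \textbf{registers}. Register
\(j\) holds a name, which represents a set \(V_j\), and \textbf{data}
\((x_j,p_j,p'_j,q_j,q'_j)\). The block \(x_j\) has \(2m\) variables, and each of the
other four blocks has \(2(m+4)\). Register \(j\) is \textbf{linked} if there are
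\(i\neq j\), \(u\in V_i\) and \(v\in V_j\) such that \(u\) and \(v\) are equal or
nonadjacent. Using square brackets for truth values, define
\[
\alpha_j:=[j\text{ is linked}]\lor\bigl([V_j\neq\emptyset]\land\widehat A(x_j)\bigr)
\]
and
\begin{equation}\label{eq:f}
f:=\bigvee_{j=1}^k\Bigl(\widehat P_j(p'_j\lor\alpha_jp_j)\land
\widehat Q_j(q'_j\lor\alpha_jq_j)\Bigr).
\end{equation}
Here \(\alpha_jp_j\) is \(p_j\) if \(\alpha_j=1\) and \(\zero\) otherwise, and
likewise for \(\alpha_jq_j\). Finally, set
\[
K:=\bigl\lfloor(32k+3+1/k)\,T\bigr\rfloor .
\]
The reduction outputs \((f,K)\). The function \(f\) is monotone and has
\(O(\log n)\) variables, so its truth table can be written in polynomial time.

The idea is as follows. The budget pays for one copy of each heavy table and three
copies of \(A\). Two registers may share a copy of \(A\) when they name vertices of
the same color, because they are then linked and the value of \(A\) is irrelevant.
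If they name adjacent vertices, setting \(x_i=\one\) in one register floods the
shared copy with ones and makes it useless to the other. A circuit could avoid this
by first finding out whether register \(i\) matters, and letting \(x_i\) through
only if it does. The heavy tables rule this out. Whether register \(i\) matters
depends on \(P_i\) and \(Q_i\), and a circuit that stores them only once has to
compute \(\alpha_i\) before it consults them.

\subsection{Left to right direction}

Suppose that \(G\) has a proper coloring with color classes \(I_1,I_2,I_3\). For
\(c=1,2,3\), let \(\bar x_c\) be the coordinatewise disjunction of those \(x_j\) for
which \(V_j\) meets \(I_c\). Then
\begin{equation}\label{eq:share}
\alpha_j=[j\text{ is linked}]\lor
\bigvee_{c=1}^3\bigl([V_j\cap I_c\neq\emptyset]\land\widehat A(\bar x_c)\bigr).
\end{equation}
This is clear when \(j\) is linked. When it is not, no other set \(V_i\) meets a
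class that \(V_j\) meets, so \(\bar x_c=x_j\) for every such class.

The bits \([v\in V_j]\), the bits in square brackets in~\eqref{eq:share} and the
blocks \(\bar x_c\) can be computed with \(O(n^2)\) gates. Apart from another
\(O(m)\) gates, evaluating~\eqref{eq:share} and~\eqref{eq:f} then takes three copies
of \(\widehat A\) and one copy of each \(\widehat P_j\) and \(\widehat Q_j\). For
every choice of the tables, Lemma~\ref{lem:lupanov} gives
\[
M(f)\leq(3+2k\cdot16+o(1))\,T\leq K .
\]

\subsection{Right to left direction}

Suppose that \(G\) is a negative instance. We show that with probability \(1-o(1)\),
\begin{equation}\label{eq:goal}
M(f)>(32k+3+7/k)\,T .
\end{equation}
This proves Theorem~\ref{thm:main} with \(\varepsilon=1/(6k^2)\).

We begin by making precise what it means to store a table. Put
\[
N:=(33k^2)^2,\qquad b:=T\sqrt m .
\]
We only consider circuits with at most \(33kT\) gates, so every label can be written
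with \(m\) bits. Fix a universal Turing machine. Let \(X\) be one of the \(2k+1\)
tables. A set \(S\) of gates \textbf{determines} \(X\) if some program of at most
\(b\) bits outputs \(X\) when it is given \(G\), the skeleton, the set \(S\), the
labels of \(S\) and, if \(X\) is heavy, the table \(A\). Whenever we verify this
property, the program will be a fixed algorithm together with \(O(T)\) bits of
advice, which is fewer than \(b\).

The \(s\)-\textbf{excess} of a list \(S_1,\dots,S_r\) of sets of gates is
\[
\sum_{g}\max\bigl(0,\ |\{i\mid g\in S_i\}|-s\bigr),
\]
where \(g\) ranges over all gates. The first claim says that if each set determines
\(X\) and the excess is small, then the circuit pays for \(r/s\) copies of \(X\).

\begin{claim}\label{cl:count}
With probability \(1-o(1)\), no table is constant and the following holds for every
circuit for \(f\) of size \(t\leq33kT\). Let \(1\leq s\leq r\leq3kN\) be integers,
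and let \(S_1,\dots,S_r\) be sets of gates with \(s\)-excess \(E\), each of which
determines the same table \(X\). Then
\[
t\geq
\begin{cases}
(32k+r/s)\,T-2E/s-O(T/\sqrt m), & X=A,\\[2pt]
(32k-16+16r/s)\,T-2E/s-O(T/\sqrt m), & X\text{ heavy}.
\end{cases}
\]
\end{claim}

\begin{proof}
With probability \(1-o(1)\) no table is constant. It suffices to prove the rest for
each of the \(2k+1\) choices of \(X\) separately. Put \((\omega,\rho):=(1,32k)\) if
\(X=A\), and \((\omega,\rho):=(16,32k-16)\) otherwise. Then \(X\) has \(\omega2^m\)
entries, and the tables other than \(A\) and \(X\) have \(\rho2^m\) entries in total.

A \emph{decoder} consists of a skeleton with at most \(33kT\) gates, a set of its
gates and a program of at most \(b\) bits. There are \(2^{O(b)}\) decoders. A
\emph{labeling} of a skeleton with \(t\) gates is any assignment of \(m\)-bit
strings to its \(t+1\) free positions. For a decoder \(D\), let \(\pi_D\) be the
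fraction of labelings on which \(D\) outputs \(X\). The input of \(D\) is
independent of \(X\), so \(\pi_D\) has expectation at most \(2^{-\omega2^m}\). By
Markov's inequality and a union bound, with probability \(1-o(1)\) we have
\begin{equation}\label{eq:markov}
\pi_D\leq2^{-\omega2^m+O(b)}\qquad\text{for every decoder }D .
\end{equation}
This event depends only on \(A\) and \(X\). Fix values of them for which it holds.

Now fix \(r\), \(s\) and decoders \(D_1,\dots,D_r\) with a common skeleton of size
\(t\). Let their sets be \(S_1,\dots,S_r\), with \(s\)-excess \(E\). Choose subsets
\(S'_i\subseteq S_i\) so that every gate lies in at most \(s\) of them and
\(\sum_i|S_i\setminus S'_i|=E\). Let \(\mathcal E_i\) consist of the labelings on
which \(D_i\) can be made to output \(X\) by changing only labels of
\(S_i\setminus S'_i\). Membership in \(\mathcal E_i\) depends only on the labels of
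\(S'_i\), and the density of \(\mathcal E_i\) is at most
\(2^{2m|S_i\setminus S'_i|}\pi_{D_i}\). By Lemma~\ref{lem:shearer}
and~\eqref{eq:markov}, the number of labelings on which all \(r\) decoders output
\(X\) is at most
\[
2^{\,mt+2mE/s-(r/s)\omega2^m+O(b)} .
\]

If no heavy table is constant, then all of them can be read off from \(f\). To see
this, set every variable outside \(p'_j\) and \(q'_j\) to \(0\), which leaves
\(\widehat P_j(p'_j)\land\widehat Q_j(q'_j)\). Hence each labeling gives a circuit
for \(f\) for at most one choice of the remaining tables in which no table is
constant. Since \(2^m=mT\), the probability that no table is constant and one of the
counted labelings computes \(f\) is at most
\[
2^{\,m\,(t+2E/s-(\rho+\omega r/s)T)+O(b)} .
\]
Suppose that \(t<(\rho+\omega r/s)T-2E/s-cT/\sqrt m\) for a constant \(c\). Then this
probability is at most \(2^{-cb+O(b)}\), where the implied constant does not depend
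on \(c\). There are \(2^{O(b)}\) choices of \(r\), \(s\) and the decoders, so a union
bound finishes the proof once \(c\) is large enough.
\end{proof}

Fix tables for which Claim~\ref{cl:count} holds. Assume that~\eqref{eq:goal} fails,
and let \(C\) be a circuit for \(f\) of size \(t\leq(32k+3+7/k)T\). In particular,
\begin{equation}\label{eq:small}
t\leq(32k+4)T\leq33kT\qquad\text{and}\qquad t/\sqrt N\leq T/k .
\end{equation}
We write \(g(\sigma)\) for the value of a gate \(g\) of \(C\) under an assignment
\(\sigma\).

For \(c\in\{0,1\}^{m+4}\), the \(P\)-\textbf{probe} and the \(Q\)-\textbf{probe}
with address \(c\) are the data
\[
(\one,\one,\one,\zero,\enc{c})\qquad\text{and}\qquad
(\one,\zero,\enc{c},\one,\one),
\]
respectively. In register \(j\), the first is called \textbf{silent} if
\(Q_j(c)=0\), and the second if \(P_j(c)=0\). When register \(j\) holds a silent
probe, the \(j\)th disjunct of~\eqref{eq:f} is \(0\), whatever the value of
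\(\alpha_j\).

We will choose silent probes \(\zeta_1,\dots,\zeta_k\) for the registers, one after
another. Suppose that \(\zeta_1,\dots,\zeta_{j-1}\) have been chosen. For a vertex
\(v\) and data \(\xi=(x,p,p',q,q')\), we define two assignments.
\begin{itemize}
\item In \(\low_{j,v}[\xi]\), register \(j\) has name \(\code(v)\) and data \(\xi\),
and all other variables are \(0\).
\item The assignment \(\high_{j,v}[\xi]\) is the same, except that every register
\(i<j\) has name \(\bigvee_{u\in\Gamma(v)}\code(u)\) and data \(\zeta_i\).
\end{itemize}
In both assignments, register \(j\) is not linked and the other registers contribute
\(0\) to~\eqref{eq:f}. Therefore \(f\) takes the same value on both, namely
\[
H_j(\xi):=\widehat P_j\bigl(p'\lor\widehat A(x)p\bigr)\land
\widehat Q_j\bigl(q'\lor\widehat A(x)q\bigr).
\]

Given a probe \(\zeta\), we build a circuit \(C(j,v,\zeta)\) whose variables are the
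data of register \(j\). Start from \(C\), and fix the other variables as in
\(\low_{j,v}\). Replace every gate \(g\) with \(g(\high_{j,v}[\zero])=1\) by the
constant \(1\). Among the other gates, replace those with
\(g(\low_{j,v}[\zeta])=0\) by the constant \(0\). The gates that remain form the set
\[
U(j,v,\zeta):=\{g\mid g(\low_{j,v}[\zeta])=1\text{ and }g(\high_{j,v}[\zero])=0\}.
\]
We still regard the replaced gates as gates of \(C(j,v,\zeta)\), with constant
values. Recording which gates were replaced, and by which constants, takes \(O(T)\)
bits. We include this record in the advice whenever a program simulates one of these
circuits, unless we say how to compute it.

\begin{claim}\label{cl:sandwich}
The circuit \(C(j,v,\zeta)\) outputs \(H_j(\xi)\) on every \(\xi\leq\zeta\).
\end{claim}

\begin{proof}
We show by induction that on input \(\xi\), the value of every gate \(g\) of
\(C(j,v,\zeta)\) lies between \(g(\low_{j,v}[\xi])\) and \(g(\high_{j,v}[\xi])\).
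The corresponding statement holds for variables and constants. If \(g\) was replaced
by \(1\), then \(g(\high_{j,v}[\xi])\geq g(\high_{j,v}[\zero])=1\). If it was
replaced by \(0\), then \(g(\low_{j,v}[\xi])\leq g(\low_{j,v}[\zeta])=0\). The
remaining gates inherit the bounds from their inputs by monotonicity. At the output,
both bounds equal \(H_j(\xi)\).
\end{proof}

The next claim is where the heavy tables give us control over the structure of \(C\).

\begin{claim}\label{cl:probe}
There is a silent probe \(\zeta_j\) for register \(j\) such that \(U(j,v,\zeta_j)\)
determines \(A\) for every vertex \(v\).
\end{claim}

\begin{proof}
Let \(\zeta\) be a probe with address \(c\), and let \(a\in\{0,1\}^m\). Put
\[
\xi_a:=
\begin{cases}
(\enc{a},\one,\zero,\zero,\enc{c}), & \zeta\text{ is a \(P\)-probe},\\
(\enc{a},\zero,\enc{c},\one,\zero), & \zeta\text{ is a \(Q\)-probe}.
\end{cases}
\]
Let \(\val_{v,\zeta}(a)\in\{0,1\}^t\) list the values of the gates of
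\(C(j,v,\zeta)\) on \(\xi_a\), in the order of \(C\). If \(\zeta\) is not silent,
then by Claim~\ref{cl:sandwich} the last entry of this vector is \(A(a)\).

We first show the following.
\begin{quote}
\((*)\) Let \(\zeta\) be a \(Q\)-probe that is not silent. Then, for all \(v\) and
\(a\), the set of gates whose entry in \(\val_{v,\zeta}(a)\) equals \(A(a)\)
determines \(Q_j\). The same holds for \(P\)-probes and \(P_j\).
\end{quote}
Call this set \(S\), and let \(e\) range over \(\{0,1\}^{m+4}\). If \(A(a)=1\),
consider the inputs \((\enc{a},\zero,\enc{c},\enc{e},\zero)\). They lie below
\(\xi_a\), so on them every gate outside \(S\) has value \(0\). If \(A(a)=0\),
consider instead the inputs \((\enc{a},\zero,\enc{c},\one,\enc{e})\). They lie above
\(\xi_a\), so on them every gate outside \(S\) has value \(1\). In both cases the
inputs lie below \(\zeta\), and Claim~\ref{cl:sandwich} shows that the output is
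\(Q_j(e)\). With \(j,v,a,c\) and \(A(a)\) in the advice, the labels of \(S\)
therefore suffice to compute every \(Q_j(e)\). The argument for \(P\)-probes is
symmetric. This proves \((*)\).

For \(0\leq\tau\leq t\), call a probe \(\zeta\) \emph{\(\tau\)-good} if for every
vertex \(v\) there is a vector \(w\in\{-N,\dots,N\}^t\), supported on the first
\(\tau\) gates, such that
\begin{equation}\label{eq:separate}
w\cdot\val_{v,\zeta}(a)>w\cdot\val_{v,\zeta}(a')
\qquad\text{whenever }A(a)=1\text{ and }A(a')=0 .
\end{equation}
If \(\zeta\) is \(\tau\)-good, then \(U(j,v,\zeta)\) determines \(A\) for every
\(v\). Indeed, the labels of this set suffice to compute each \(\val_{v,\zeta}(a)\),
and \(j,v,\zeta\), the vector \(w\) and a threshold for the inner product take
\(O(T)\) bits of advice. So it is enough to find a silent probe that is
\(\tau\)-good for some \(\tau\).

Every nonsilent probe is \(t\)-good, as we can let \(w\) select the output gate. No
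probe is \(0\)-good, and nonsilent probes of both kinds exist, because no table is
constant. Hence there is a least \(\tau\geq1\) such that all nonsilent \(P\)-probes
are \(\tau\)-good or all nonsilent \(Q\)-probes are \(\tau\)-good. By symmetry,
assume the former. We show that some silent \(P\)-probe is \(\tau\)-good as well.

Suppose that none is. Then \(Q_j(c)=1\) holds exactly when the \(P\)-probe with
address \(c\) is \(\tau\)-good. Let \(F\) be the set of the first \(\tau\) gates. Its
gates are fed only by variables, constants and other gates of \(F\), so the labels
of \(F\) suffice to evaluate them under any assignment. With \(j\) and
\(\zeta_1,\dots,\zeta_{j-1}\) as advice, a program can thus find, for all \(v\) and
\(\zeta\), which gates of \(F\) are replaced in \(C(j,v,\zeta)\), and can compute the
entries of every \(\val_{v,\zeta}(a)\) on \(F\). Given \(A\), it can then test
\(\tau\)-goodness by exhaustive search. Consequently \(F\) determines \(Q_j\).

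By the minimality of \(\tau\), some nonsilent \(Q\)-probe \(\zeta\) is not
\((\tau-1)\)-good. Let \(v\) be a vertex that witnesses this. We define vectors
\(w_0,\dots,w_N\), supported on the first \(\tau-1\) gates, starting from \(w_0:=0\).
For \(1\leq i\leq N\), the entries of \(w_{i-1}\) will have absolute value at most
\(i-1\), so \(w_{i-1}\) violates~\eqref{eq:separate}. Choose \(a_i\) and \(a'_i\)
with \(A(a_i)=1\) and \(A(a'_i)=0\) that exhibit the violation. Let \(d_i\) agree
with \(\val_{v,\zeta}(a_i)-\val_{v,\zeta}(a'_i)\) on the first \(\tau-1\) gates and
vanish elsewhere, and put \(w_i:=w_{i-1}+d_i\). Since \(w_{i-1}\cdot d_i\leq0\), we
have \(\|w_i\|_2^2\leq\|w_{i-1}\|_2^2+t\). Therefore
\[
\|w_N\|_1\leq\sqrt t\,\|w_N\|_2\leq t\sqrt N .
\]

Now form a list of \(3N\) sets. For each \(i\), it contains the set of gates with
entry \(1\) in \(\val_{v,\zeta}(a_i)\), the set of gates with entry \(0\) in
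\(\val_{v,\zeta}(a'_i)\), and a copy of \(F\). By \((*)\) and the above, each of
these sets determines \(Q_j\). A gate \(g\) among the first \(\tau-1\) lies in
exactly \(2N+w_N(g)\) of the sets. Gate number \(\tau\) lies in at most \(3N\) of
them, and every later gate in at most \(2N\). So the \(2N\)-excess of the list is at
most \(t\sqrt N+N\). Claim~\ref{cl:count} with \(r=3N\) and \(s=2N\) gives
\[
t\geq(32k-16+24)\,T-t/\sqrt N-o(T)\geq(32k+8-1/k-o(1))\,T,
\]
which contradicts~\eqref{eq:small}.
\end{proof}

Apply Claim~\ref{cl:probe} for \(j=1,\dots,k\) in turn, and write
\(U_{j,v}:=U(j,v,\zeta_j)\). Each of these \(kn\) sets determines \(A\). It remains
to show that they overlap too little for \(C\) to be small.

Let \(i<j\), and let \(u\) and \(v\) be adjacent. Then
\[
\low_{i,u}[\zeta_i]\leq\high_{j,v}[\zero].
\]
A gate of \(U_{i,u}\) has value \(1\) under the left assignment, and a gate of
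\(U_{j,v}\) has value \(0\) under the right one. By monotonicity, the two sets are
disjoint. Thus \(U_{i,u}\cap U_{j,v}=\emptyset\) whenever \(i\neq j\) and \(u\) and
\(v\) are adjacent.

Fix a gate \(g\). By the disjointness just proved, the vertices \(v\) such that
\(g\in U_{j,v}\) for at least two values of \(j\) form an independent set. As \(G\)
is a negative instance, the number of pairs \((j,v)\) with \(g\in U_{j,v}\) is at
most
\[
n+k(1/3-2/k)n=(1/3-1/k)\,kn .
\]

Put \(r:=3kN\) and \(s:=(1/3-1/k)r=(k-3)N\), and sample \(r\) pairs \((j,v)\)
independently and uniformly. The number of sampled pairs with \(g\in U_{j,v}\) is
binomial, with mean at most \(s\) and standard deviation at most \(\sqrt r/2\). Hence
the expected \(s\)-excess of the sampled list of sets is at most \(t\sqrt r/2\). Fix
a sample whose excess \(E\) is at most this value. Since \(k\geq12\),
\[
\frac{2E}{s}\leq\frac{t\sqrt{3k}}{(k-3)\sqrt N}\leq\frac{t}{\sqrt N}\leq\frac Tk
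\qquad\text{and}\qquad
\frac rs=\frac{3k}{k-3}\geq3+\frac9k .
\]
Claim~\ref{cl:count} with \(X=A\) now yields \(t\geq(32k+3+8/k-o(1))\,T\), contrary
to the choice of \(C\). This establishes~\eqref{eq:goal} and completes the proof of
Theorem~\ref{thm:main}.

\end{document}
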